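\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbf{N}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sym}{\mathrm{sym}^{2}}

\begin{document}

\title{The second moment and simple central zeros\\ of ring class twists of modular L-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be a newform of even weight and $K$ an imaginary quadratic field of discriminant prime to its level. We prove the conjectured asymptotic for the mean square of the central values, or central derivatives, of the twists of $f$ by ring class characters of $K$, ordered by conductor. When the root number is $-1$, we show in every weight that a positive proportion of these twists vanish to order exactly one.
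\end{abstract}

\section{Introduction and statement of results}

Let $f$ be a holomorphic newform and $K$ an imaginary quadratic field. Twisting $f$ by the ring class characters of $K$ produces one of the basic self-dual families of L-functions, the one attached to toric periods and Heegner cycles. Almost all of its members are expected to vanish at the center to the least order that the root number allows. The evidence is of two kinds:
\begin{itemize}
\item For characters whose conductor is a power of a fixed prime, Cornut and Vatsal [CV] prove this in weight two. In higher weight, Chida and Hsieh [ChH] treat central values, and Castella and Hsieh [CaH] prove the nontriviality of Heegner cycles. The latter does not give the nonvanishing of central derivatives, because the height pairing is not known to be nondegenerate.
\item For the characters of a single class group of large discriminant, Michel and Venkatesh [MV] and Templier [Te] evaluate the first moment. Combined with subconvexity, this shows that the number of nonvanishing twists is at least a small power of the discriminant. Burungale and Tian [BT] obtain qualitative results over CM fields.
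\end{itemize}
In this paper we evaluate the second moment, with $K$ fixed and the conductor varying. There are about $Q^{2}$ characters of conductor at most $Q$, and their L-functions have conductor about $Q^{4}$, so a sharp bound for the second moment just recovers the convexity bound. Two well-known problems lie at the same threshold. The second moment of quadratic twists of $f$ was found under GRH by Soundararajan and Young [SY] and unconditionally by Li [Li]. The eighth moment of Dirichlet L-functions is known after a further short average along the critical line [CLMR].

We fix the following notation. The field $K$ has discriminant $-D$, quadratic character $\eta$ and ring of integers $\OO$. The form $f$ has weight $2\kappa\geq2$, trivial character and level $N$ prime to $D$. Let $a(\fn)$ be the normalized Hecke eigenvalues of its base change to $K$, and put
\[
L(s,\chi)=\sum_{\fn\subset\OO}a(\fn)\chi(\fn)\N\fn^{-s}.
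\]
Let $\mathscr{F}$ be the set of ring class characters $\chi$ whose conductor $c(\chi)$ is prime to $ND$. For $\chi\in\mathscr{F}$ this series is the Rankin-Selberg L-function $L(s,f\otimes\theta_{\chi})$. Its root number is $\eta(-N)=(-1)^{j}$, where $j\in\{0,1\}$. Finally, let
\[
\mathfrak{C}=\operatorname*{res}_{s=1}\sum_{r\geq1}\frac{\varpi(r)}{r^{s}}\sum_{\fm\fn=(r)}a(\fm)a(\fn),\qquad
\varpi(r)=\prod_{p\mid r,\;p\nmid ND}\Big(1-\frac1p\Big)\prod_{\fp\mid p}(1-\N\fp^{-2})^{-1}.
\]
This constant equals $L(1,\eta)^{3}L(1,\sym f)^{3}L(1,\sym f\otimes\eta)$ times an absolutely convergent Euler product, and it is positive.

\medskip
\textbf{Theorem 1.1.} \emph{Let $W\geq0$ be a nonzero smooth function with compact support in $(0,\infty)$. As $Q\to\infty$, we have
\[
\frac{\sum_{\chi\in\mathscr{F}}W(c(\chi)/Q)\,L^{(j)}(\frac12,\chi)^{2}}{\sum_{\chi\in\mathscr{F}}W(c(\chi)/Q)}
=\frac{4\mathfrak{C}}{2j+1}(\log Q^{2})^{2j+1}+O_{\varepsilon}\big((\log Q)^{2j+\frac12+\varepsilon}\big).
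\]}

This is the leading term predicted by the moment conjectures [CFKRS]. The summands are nonnegative, so approximating a sharp cutoff from above and below gives

\medskip
\textbf{Corollary 1.2.} \emph{The mean of $L^{(j)}(\frac12,\chi)^{2}$ over the $\chi\in\mathscr{F}$ with $c(\chi)\leq Q$ is asymptotic to $\frac{4\mathfrak{C}}{2j+1}(\log Q^{2})^{2j+1}$.}
\medskip

A saving of a power of $\log Q$ leaves no room for a mollifier of the usual length. For the derivative we can get around this.

\medskip
\textbf{Theorem 1.3.} \emph{Suppose that $\eta(-N)=-1$. For all large $Q$, there are $\gg Q^{2}$ characters $\chi\in\mathscr{F}$ with $c(\chi)\leq Q$ and $L'(\frac12,\chi)\neq0$. Thus a positive proportion of the $L(s,\chi)$ have a simple zero at the center.}
\medskip

The case of main interest is $\kappa>1$. In weight two the Gross-Zagier formula allows one to spread nonvanishing along Galois orbits of characters, but no such principle is known for derivatives in higher weight. We have not computed the proportion, and the argument does not apply when $j=0$.

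The proofs run as follows. The approximate functional equation expresses $L^{(j)}(\frac12,\chi)$ as a sum of length $Q^{2}$. As in [SY] and [Li], we cut it slightly short. Averaging the square of the shortened sum over $\chi$ leads to sums of Hecke eigenvalues over the orders $\mathbf{Z}+c\OO$, which we evaluate by the divisor switching of Conrey, Iwaniec and Soundararajan [CIS]. The discarded piece must be bounded with a loss of less than one logarithm, and for this we prove a large sieve inequality.

Let $\mathscr{X}$ be the set of idele class characters of $K$ which are trivial on the ideles of $\mathbf{Q}$. Each $\chi\in\mathscr{X}$ has conductor $c\OO$ for some integer $c=c(\chi)\geq1$, and infinity type $(\gamma/\overline{\gamma})^{k}$ for some integer $k=k(\chi)$. The ring class characters are those with $k=0$. Put $q(\chi)=c(1+|k|)$ and $\psi(c)=c\prod_{p\mid c}(1+1/p)$. An ideal is \emph{primitive} if no rational integer greater than $1$ divides it.

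\medskip
\textbf{Theorem 1.4.} \emph{Let $X,Y\geq1$, and let $b_{\fa}$ be complex numbers supported on primitive ideals with $X\leq\N\fa<2X$. Then
\[
\sum_{\substack{\chi\in\mathscr{X}\\ Y\leq q(\chi)<2Y}}\frac{c(\chi)}{\psi(c(\chi))}\Big|\sum_{\fa}b_{\fa}\chi(\fa)\Big|^{2}\ll_{K}(X+Y^{2})\sum_{\fa}|b_{\fa}|^{2}.
\]}

The closest earlier result is Young's large sieve for self-dual Eisenstein series [Y], which concerns $\mathbf{Q}\times\mathbf{Q}$ in place of $K$. Its proof alternates divisor switching with functional equations and loses a factor $(XY)^{\varepsilon}$, which would be fatal here. We also switch divisors, but we use an antisymmetric weight, as in the $\delta$-symbol of [DFI]. The point is that the weight can be chosen so that every character enters the resulting identity with a positive coefficient.

Section two collects preliminaries. In section three we deduce Theorems 1.1 and 1.3 from Theorem 1.4 and a twisted moment estimate, Proposition 3.1. That proposition is proved in section four. Section five contains the proof of Theorem 1.4, and uses nothing from the preceding sections except the description of $\mathscr{X}$.

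\section{Background and lemmas}

Implied constants may depend on $f$, $K$ and $W$. The letter $C$ denotes a large constant, not always the same one.

\subsection{Characters and L-functions}

We view $\chi\in\mathscr{X}$ as a completely multiplicative function on ideals which vanishes on those not prime to $c=c(\chi)$. On principal ideals prime to $c$ we have $\chi((\gamma))=\xi(\gamma)(\gamma/\overline{\gamma})^{k}$, where $\xi$ is a character of $(\OO/c)^{\times}/(\mathbf{Z}/c)^{\times}$ which does not come from a proper divisor of $c$. Let $h$ be the class number of $K$ and $w_{K}$ its number of units. A pair $(\xi,k)$ arises from exactly $h$ characters if $\xi(\gamma)(\gamma/\overline{\gamma})^{k}$ is trivial on units, and from none otherwise. The group $(\OO/d)^{\times}/(\mathbf{Z}/d)^{\times}$ has order $g(d)=d\prod_{p\mid d}(1-\eta(p)/p)$. Writing $\OO_{d}=\mathbf{Z}+d\OO$, we therefore have, for $\fk$ prime to $d$,
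\begin{equation}\label{orth}
\sum_{c(\chi)\mid d,\;k(\chi)=k}\chi(\fk)=\frac{h\,g(d)}{w_{K}}\sum_{\gamma\in\OO_{d},\;(\gamma)=\fk}(\gamma/\overline{\gamma})^{k}.
\end{equation}

Let $\lambda(n)$ be the normalized eigenvalues of $f$. Since $(N,D)=1$, the form $f$ does not have complex multiplication by $K$, and its base change $\pi_{K}$ is cuspidal. The $a(\fn)$ are real, $a(\overline{\fn})=a(\fn)$, and $|a(\fn)|\leq\tau(\fn)$ by Deligne's bound. For $\chi\in\mathscr{X}$, the series $L(s,\chi)$ is $L(s,\pi_{K}\otimes\chi)$ with the Euler factors at primes dividing $(c,N)$ removed, so it is entire. For $\chi\in\mathscr{F}$ the functional equation says that
\begin{equation}\label{fe}
c^{2s}\gamma_{f}(s)L(\tfrac12+s,\chi),\qquad\text{where }\gamma_{f}(s)=\Big(\frac{ND}{4\pi^{2}}\Big)^{s}\frac{\Gamma(\kappa+s)^{2}}{\Gamma(\kappa)^{2}},
\end{equation}
is multiplied by $(-1)^{j}$ under $s\mapsto-s$.

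The functions $L(s,\sym f)$ and $L(s,\sym f\otimes\eta)$ are entire and do not vanish at $s=1$ ([GJ]; [IK, \S5.12]). Consequently
\begin{equation}\label{mertens}
\sum_{p\leq y}\frac{\eta(p)}{p},\qquad\sum_{p\leq y}\frac{\lambda(p)^{2}-1}{p},\qquad\sum_{p\leq y}\frac{\eta(p)(\lambda(p)^{2}-1)}{p}\qquad\text{are bounded.}
\end{equation}
We shall meet the Euler products
\[
\mathcal{A}(s)=\sum_{r\geq1}a((r))r^{-s},\qquad\mathcal{R}(s)=\zeta_{K}(s)L(s,\sym f)L(s,\sym f\otimes\eta).
\]
For $p\nmid N$, the factor $\mathcal{A}_{p}(s)$ is that of $L(s,\sym f)L(s,\eta)/\zeta(2s)$. For $p\mid N$ it is $(1-a((p))p^{-s})^{-1}$, with $|a((p))|\leq1$. So in $\re s\geq\frac45$ the function $\mathcal{A}$ is holomorphic of polynomial growth, and $\mathcal{A}_{p}(s)^{\pm1}=1+O(p^{-\re s})$.

\subsection{Mean squares}

A \emph{block} of length $X\geq1$ is a sum
\[
S(\chi)=\sum_{\fn}\frac{a(\fn)\chi(\fn)}{\sqrt{\N\fn}}V\Big(\frac{\N\fn}{X}\Big),
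\]
where $V$ is smooth and supported in $[\frac12,2]$, and its derivatives up to a sufficiently large fixed order are $O(1)$. The constant $1$ is a block of length $1$.

\medskip
\textbf{Lemma 2.1.} \emph{Let $Y\geq1$. For a block $S$ of length $X$, in which $V$ may depend on $\chi$, we have
\begin{equation}\label{block}
\sum_{Y\leq q(\chi)<2Y}|S(\chi)|^{2}\ll(X+Y^{2})(\log\log16Y)^{C}.
\end{equation}
Moreover, if $\mathcal{I}(\chi)=\int_{\mathbf{R}}|L(\frac12+it,\chi)|^{2}(1+|t|)^{-A}dt$ with $A$ a large constant, then
\begin{equation}\label{crude}
\sum_{q(\chi)\leq Y}\mathcal{I}(\chi)\ll Y^{2}(\log2Y)^{C}.
\end{equation}}

\emph{Proof.} Write $\fn=r\fa$ with $\fa$ primitive. Mellin inversion gives
\[
S(\chi)=\frac{1}{2\pi i}\int_{(1)}\widetilde{V}(s)\frac{\mathcal{A}(1+2s)}{\prod_{p\mid c}\mathcal{A}_{p}(1+2s)}\sum_{\N\fa\leq2X}\frac{a_{s}(\fa)\chi(\fa)}{\sqrt{\N\fa}}\Big(\frac{X}{\N\fa}\Big)^{s}ds,
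\]
where $a_{s}$ is the multiplicative function on primitive ideals with
\[
a_{s}(\fp^{m})=\mathcal{A}_{p}(1+2s)^{-1}\sum_{i\geq0}a(p^{i}\fp^{m})p^{-i(1+2s)}.
\]
Move to $\re s=-\sigma$, where $\sigma=(10\log\log16Y)^{-1}$. On this line the product over $p\mid c$ and its inverse are $\ll(\log\log16Y)^{C}$. Also $a_{s}(\fp)=a(\fp)+O(p^{-4/5})$ and $a_{s}(\fp^{m})\ll m$. By \eqref{mertens} and the standard bound for nonnegative multiplicative functions [HT, Theorem 01], we get $\sum_{\N\fa\leq x}|a_{s}(\fa)|^{2}\ll x$. Now apply Minkowski's inequality, and then Theorem 1.4 to each range $\N\fa\asymp2^{-i}X$. That range carries a factor $2^{-i\sigma}$, and $\sum_{i}2^{-i\sigma}\ll1/\sigma$. Since $\psi(c)/c\ll\log\log16Y$, we obtain \eqref{block}.

The analytic conductor of $L(\frac12+it,\pi_{K}\otimes\chi)$ is $\ll q(\chi)^{4}(1+|t|)^{4}$. For $Y\leq q(\chi)<2Y$, the approximate functional equation [IK, Theorem 5.3, Proposition 5.4] and a dyadic partition of unity give
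\[
L(\tfrac12+it,\chi)\ll(1+|t|)^{C}\sum_{\fm\mid N^{\infty}}\frac{\tau(\fm)}{\sqrt{\N\fm}}\sum_{X=1,2,4,\dots}\frac{|S_{X,\fm,t}(\chi)|}{1+X/Y^{2}}.
\]
Here $S_{X,\fm,t}$ is a block of length $X$, and the sum over $\fm$ restores the missing Euler factors. So \eqref{crude} follows from \eqref{block}. $\square$

\subsection{A random model}

Define a random completely multiplicative function $\X$ on ideals, independently above each rational prime $p$, as follows. With probability $1-\varpi(p)$ it vanishes at the primes above $p$. Otherwise $\X(\fp)=\overline{\X(\overline{\fp})}$ is uniform on the unit circle if $p$ splits, $\X(\fp)=1$ if $p$ is inert, and $\X(\fp)$ is a uniform sign if $p$ ramifies. Thus $\E\,\X(\fk)=\varpi(r)$ if $\fk=(r)$ with $r$ a positive integer, and $\E\,\X(\fk)=0$ otherwise.

We use mollifiers of the type introduced by Radziwi\l\l{} and Soundararajan [RS], and compute their moments in the model, as in [LR]. Put $P_{p}=\lambda(p)(\chi(\fp)+\chi(\overline{\fp}))/\sqrt{p}$ if $p\nmid N$ splits, and $P_{p}=0$ otherwise. Inside $\E$ it is understood that $\chi=\X$. Let $E_{k}(x)=\sum_{i\leq k}x^{i}/i!$. For even $k$ and real $x$,
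\begin{equation}\label{trunc}
E_{k}(x)>0,\qquad|E_{k}(x)-e^{x}|\leq e^{e|x|-k}.
\end{equation}
Given $H\geq20$ and even integers $k_{0}<k_{1}<\cdots$, with $k_{0}$ sufficiently large, put
\begin{equation}\label{moll}
\mathcal{P}_{m}=\sum_{2^{-m-1}H<\log p\leq2^{-m}H}P_{p},\qquad M=\prod_{m\geq0}E_{k_{m}}(-\mathcal{P}_{m}).
\end{equation}
Write $L_{\X}(s)=L(\frac12+s,\X)$, and define, initially for real parts greater than $\frac12$,
\begin{gather*}
G(s_{1},s_{2})=(s_{1}+s_{2})\E[L_{\X}(s_{1})L_{\X}(s_{2})],\qquad F_{M}(s)=\E[L_{\X}(s)M],\\
G_{M}(s_{1},s_{2})=(s_{1}+s_{2})\E[L_{\X}(s_{1})L_{\X}(s_{2})M^{2}].
\end{gather*}

\textbf{Lemma 2.2.} \emph{These functions extend holomorphically, with polynomial growth, to real parts $\geq-\frac1{20}$, and $G(0,0)=\mathfrak{C}>0$. For real parts in $[-1/H,1/H]$ we have
\[
F_{M}(s)\ll H^{-1/2}(1+H|s|)^{C},\qquad G_{M}(s_{1},s_{2})\ll H^{-2}(1+H|s_{1}|+H|s_{2}|)^{C}.
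\]
Furthermore $F_{M}(0)\gg H^{-1/2}$, and for $-1\leq b\leq1$ and $n\geq0$,
\begin{equation}\label{expmom}
\E\prod_{m<n}E_{k_{m}}(b\mathcal{P}_{m})\ll2^{nb^{2}/2}.
\end{equation}
These four estimates are uniform in $H$ and the $k_{m}$.}

\medskip
\emph{Proof.} Let $L_{p}(s)$ be the factor of $L_{\X}(s)$ above $p$. For $\re s\geq-\frac1{20}$,
\[
\log L_{p}(s)=P_{p}p^{-s}+(\lambda(p)^{2}-2)U_{p}p^{-1-2s}+O(p^{-5/4}),
\]
where $U_{p}=\re(\X(\fp)^{2})$. We have $\E P_{p}=0$, $\E P_{p}^{2}=(1+\eta(p))\lambda(p)^{2}/p+O(p^{-2})$ and $\E U_{p}=\frac12(1-\eta(p))+O(1/p)$. Hence
\begin{align*}
\E L_{p}(s)&=\mathcal{A}_{p}(1+2s)(1+O(p^{-5/4})),\\
\E[L_{p}(s_{1})L_{p}(s_{2})]&=\mathcal{A}_{p}(1+2s_{1})\mathcal{A}_{p}(1+2s_{2})\mathcal{R}_{p}(1+s_{1}+s_{2})(1+O(p^{-5/4})).
\end{align*}
This gives the continuation, since $M$ involves finitely many primes. Taking $s_{1}=s_{2}$ shows that $G(0,0)=\mathfrak{C}$, and this is positive because $L_{p}(0)>0$ for all $p$.

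Now let the real parts lie in $[-1/H,1/H]$, so that
\begin{equation}\label{lip}
\sum_{\log p\leq H}|p^{-s}-1|/p\ll\log(2+H|s|).
\end{equation}
By independence, $F_{M}$ and $G_{M}$ split into a factor from $\log p>H$ and a factor from $\log p\leq H$. To estimate the first, divide $\mathcal{A}$ and $\mathcal{R}$ by their Euler factors with $\log p\leq H$, and use \eqref{mertens} and \eqref{lip}. For $F_{M}$ this factor is $\ll(1+H|s|)^{C}$, and it is $\asymp1$ at $s=0$. For $G_{M}$, including $s_{1}+s_{2}$, it is $\ll H^{-1}(1+H|s_{1}|+H|s_{2}|)^{C}$.

For the second factor, let $\Xi_{m}(s)$ be the product of the $L_{p}(s)$ over the range of primes in $\mathcal{P}_{m}$. In this range $\sum1/p\ll1$, so $|\Xi_{m}(s)|^{\pm1}$ and $e^{|\mathcal{P}_{m}|}$ have bounded moments of each fixed order. By \eqref{trunc}, replacing $E_{k_{m}}$ by the exponential function in
\[
\E\big|\Xi_{m}(s)E_{k_{m}}(-\mathcal{P}_{m})\big|^{2},\qquad\E\big[\Xi_{m}(0)E_{k_{m}}(-\mathcal{P}_{m})\big]\qquad\text{or}\qquad\E E_{k_{m}}(b\mathcal{P}_{m})
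\]
changes the value by a factor $1+O(e^{-k_{m}})$. The product of these factors over $m$ is $\asymp1$. After the replacement the expectations factor over primes, and up to $O(p^{-5/4})$ we have
\begin{align*}
\log\E|L_{p}(s)e^{-P_{p}}|^{2}&=(1-\eta(p))(\lambda(p)^{2}-2)/p+O(|p^{-s}-1|/p),\\
\log\E[L_{p}(0)e^{-P_{p}}]&=(1-\eta(p))(\lambda(p)^{2}-2)/2p,\\
\log\E e^{bP_{p}}&=b^{2}(1+\eta(p))\lambda(p)^{2}/2p.
\end{align*}
Summing over $p$ with \eqref{mertens} and \eqref{lip} gives \eqref{expmom}, together with
\[
\E\Big|M\prod_{\log p\leq H}L_{p}(s)\Big|^{2}\ll H^{-1}(1+H|s|)^{C},\qquad\E\Big[M\prod_{\log p\leq H}L_{p}(0)\Big]\asymp H^{-1/2}.
\]
The remaining claims follow by Cauchy-Schwarz. $\square$

\section{Reduction to a twisted moment}

Let $Q$ be large and put $\ell=\log Q^{2}$. Write $\langle\cdot\rangle$ for the average over $\mathscr{F}$ with weight $W(c(\chi)/Q)$, and $\|\Xi\|_{p}=\langle|\Xi|^{p}\rangle^{1/p}$ for $p>0$. The total weight is $\asymp Q^{2}$; see \eqref{diag} below. Fix $0<\delta\leq\frac1{100}$. The following proposition, whose proof occupies section four, says that the model is accurate until very near the length of the approximate functional equation.

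\medskip
\textbf{Proposition 3.1.} \emph{Let $S_{1},S_{2}$ be blocks of lengths $X_{1},X_{2}$ whose weights do not depend on $\chi$. If $X_{1}X_{2}\leq Q^{4}$ and $\N\fl\leq Q$, then
\[
\langle S_{1}S_{2}\,\chi(\fl)\rangle=\E[S_{1}S_{2}\,\X(\fl)]+O_{\delta}\Big(\exp(\ell^{3\delta/2})\,\N\fl^{2}\,(X_{1}X_{2}/Q^{4})^{\delta/6}\Big).
\]}

For a real function $\Phi$, put
\[
S[\Phi]=\sum_{\fn}\frac{a(\fn)\chi(\fn)}{\sqrt{\N\fn}}\Phi(\ell-\log\N\fn).
\]
This is real, since $\overline{\chi(\fn)}=\chi(\overline{\fn})$. Let $\ell^{2\delta}\leq H\leq\ell/10$, and call $B=\sum_{\N\fl\leq Q}b(\fl)\chi(\fl)$ \emph{$H$-short} if $\sum|b(\fl)|\N\fl^{2}\leq e^{\delta H/10}$. Suppose that $\Phi(u)$ is smooth and vanishes for $u\leq H$, and that it and its derivatives are $O(\ell)$ for $u\leq\ell+1$. Then $S[\Phi]/\ell$ is a sum of $O(\ell)$ blocks of length at most $2Q^{2}e^{-H}$. So for $H$-short $B$, the proposition gives
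\begin{equation}\label{transfer}
\langle S[\Phi]^{n}B\rangle=\E[S[\Phi]^{n}B]+O(e^{-\delta H/10})\qquad(n=0,1,2).
\end{equation}
In terms of the Laplace transform $\widehat{\Phi}(s)=\int\Phi(u)e^{-su}du$, we have
\begin{equation}\label{double}
\E S[\Phi]^{2}=\frac{1}{(2\pi i)^{2}}\int_{(1)}\int_{(1)}\frac{G(s_{1},s_{2})}{s_{1}+s_{2}}e^{\ell(s_{1}+s_{2})}\widehat{\Phi}(s_{1})\widehat{\Phi}(s_{2})\,ds_{1}ds_{2}.
\end{equation}
The same formula with $G_{M}$ in place of $G$ gives $\E[S[\Phi]^{2}M^{2}]$.

Fix a smooth $\rho$ with $\rho(x)=0$ for $x\leq1$ and $\rho(x)=1$ for $x\geq2$. For $n=0,1$ put $\Phi_{n,H}(u)=u^{n}\rho(u/H)$. Then $\widehat{\Phi}_{n,H}(s)=s^{-n-1}\phi_{n}(Hs)$, where $\phi_{n}$ is a fixed entire function with $\phi_{n}(0)=1$ and rapid decay in vertical strips. Define
\[
A_{H}=\begin{cases}S[\Phi_{0,H}]&\text{if }j=0,\\ S[\Phi_{1,H}]+\vartheta_{\chi}S[\Phi_{0,H}]&\text{if }j=1,\end{cases}
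\qquad\vartheta_{\chi}=2\log\frac{c(\chi)}{Q}+\gamma_{f}'(0)\ll1.
\]
We claim that
\begin{equation}\label{edge}
\tfrac12L^{(j)}(\tfrac12,\chi)=A_{H}+R_{H},\qquad\|R_{H}\|_{2}\ll H^{j+1}(\log\ell)^{C}.
\end{equation}
Indeed, integrating \eqref{fe} against $s^{-j-1}$ gives
\[
\tfrac12L^{(j)}(\tfrac12,\chi)=\sum_{\fn}\frac{a(\fn)\chi(\fn)}{\sqrt{\N\fn}}\Psi_{j}\Big(\frac{\N\fn}{c^{2}}\Big),\qquad\Psi_{j}(x)=\frac{1}{2\pi i}\int_{(1)}\gamma_{f}(s)x^{-s}\frac{ds}{s^{j+1}}.
\]
For $x\ll1$ we have $\Psi_{0}(x)=1+O(x^{1/2})$ and $\Psi_{1}(x)=-\log x+\gamma_{f}'(0)+O(x^{1/2})$. For $x\gg1$ we have $\Psi_{j}(x)\ll x^{-2}$. These estimates may be differentiated. So $R_{H}$ is a linear combination of blocks of lengths $X=1,2,4,\dots$. The coefficient is $O((X/Q^{2})^{1/2})$ for $X<\frac12Q^{2}e^{-2H}$, it is $O((Q^{2}/X)^{2})$ for $X>2Q^{2}$, and it is $O(H^{j})$ for the $O(H)$ remaining lengths. Now \eqref{edge} follows from \eqref{block}.

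\subsection{The second moment}

Take $H=\ell^{2\delta}$ and $\Phi=\Phi_{n,H}$ in \eqref{double}. Move $s_{1}$ to the line $\frac1{40}$, and then $s_{2}$ to the line $-\frac1{20}$, where the integral is negligible. The pole at $s_{2}=-s_{1}$ contributes $O(H^{2n+1})$, as one sees by moving $s_{1}$ to the line $1/H$. In the residue at $s_{2}=0$, move $s_{1}$ to the line $-\frac1{20}$. Expanding $G$ and $\phi_{n}$ at the origin, we are left with
\[
\mathfrak{C}\operatorname*{res}_{s_{1}=0}\operatorname*{res}_{s_{2}=0}\frac{e^{\ell(s_{1}+s_{2})}}{(s_{1}+s_{2})(s_{1}s_{2})^{n+1}}+O(\ell^{2n}H)=\frac{\mathfrak{C}\,\ell^{2n+1}}{2n+1}+O(\ell^{2n}H).
\]
By \eqref{transfer} the same asymptotic holds for $\|S[\Phi_{n,H}]\|_{2}^{2}$. The triangle inequality and \eqref{edge} now give
\[
\|\tfrac12L^{(j)}(\tfrac12,\chi)\|_{2}=\Big(\frac{\mathfrak{C}\,\ell^{2j+1}}{2j+1}\Big)^{1/2}+O(\ell^{j+3\delta}).
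\]
Since $\delta$ may be taken arbitrarily small, this proves Theorem 1.1.

\subsection{Simple zeros}

Let $j=1$ and $\delta=\frac1{100}$. We split the approximate functional equation according to the distance from its end, and give each piece a mollifier short enough for \eqref{transfer}. Let $\epsilon>0$ be small and fixed. Implied constants in this subsection are independent of $\epsilon$, and $Q$ is large in terms of $\epsilon$. Put
\[
H_{m}=2^{-m}\epsilon\ell,\qquad k_{0}=2\lceil\log(1/\epsilon)\rceil,\qquad k_{m}=(m+1)k_{0},
\]
and define $\mathcal{P}_{m}$ by \eqref{moll} with $H=H_{0}$. Choose $I$ with $\ell^{2\delta}\leq H_{I}<2\ell^{2\delta}$. Then
\begin{equation}\label{pieces}
\tfrac12L'(\tfrac12,\chi)=A_{H_{0}}+\sum_{i=1}^{I}T_{i}+R_{H_{I}},\qquad T_{i}=A_{H_{i}}-A_{H_{i-1}}.
\end{equation}
For $0\leq i\leq I$, let $n(i)$ be the least $n$ with $10^{5}k_{n}H_{n}\leq H_{i}$. It is nondecreasing in $i$, and $1\leq2^{n(i)-i}\ll k_{0}^{2}(i+1)$. Put
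\[
M_{i}=H_{n(i)}^{1/2}\prod_{m\geq n(i)}E_{k_{m}}(-\mathcal{P}_{m}).
\]
The product is of the form \eqref{moll} with $H=H_{n(i)}$, so Lemma 2.2 applies to it.

The norm $\sum|b(\fl)|\N\fl^{2}$ is submultiplicative. For $\mathcal{P}_{m}^{k_{m}}$, and for $E_{k_{m}}(b\mathcal{P}_{m})$ with $|b|\leq1$, it is at most $e^{6k_{m}H_{m}}$. Since $\sum_{m\geq n}k_{m}H_{m}\leq4k_{n}H_{n}$, any product of these polynomials over $m\geq n(i)$, with at most two factors for each $m$, is $H_{i}$-short. So \eqref{transfer} allows us to compute all the moments below in the model.

\medskip
\emph{The first piece.} Let $\Xi=A_{H_{0}}M_{0}/\ell$. We claim that
\begin{equation}\label{head}
\langle\Xi\rangle\gg1,\qquad\|\Xi\|_{2}\ll k_{0}\epsilon^{-1/2}.
\end{equation}
Estimate the mollified form of \eqref{double} on the lines $\re s_{1}=\re s_{2}=1/\ell$, using Lemma 2.2. This gives
\[
\|S[\Phi_{1,H_{0}}]M_{0}\|_{2}^{2}\ll\ell^{3}/H_{n(0)},\qquad\|S[\Phi_{0,H_{0}}]M_{0}\|_{2}^{2}\ll\ell(\log\ell)^{2}/H_{n(0)}.
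\]
As $\ell/H_{n(0)}\ll k_{0}^{2}/\epsilon$, the second claim follows, and the term with $\vartheta_{\chi}$ contributes $o(1)$ to $\langle\Xi\rangle$. With $M=H_{n(0)}^{-1/2}M_{0}$, moving the contour to $\re s=-1/H_{0}$ gives
\[
\E\big[S[\Phi_{1,H_{0}}]M_{0}\big]=\frac{H_{n(0)}^{1/2}}{2\pi i}\int_{(1)}F_{M}(s)e^{\ell s}\widehat{\Phi}_{1,H_{0}}(s)\,ds=\ell H_{n(0)}^{1/2}F_{M}(0)+O(H_{0}).
\]
This is $\gg\ell$ if $\epsilon$ is small, which proves \eqref{head}.

\medskip
\emph{The later pieces.} We have $T_{i}=H_{i}S[\varphi_{1}(\cdot/H_{i})]+\vartheta_{\chi}S[\varphi_{0}(\cdot/H_{i})]$, where $\varphi_{n}(x)=x^{n}(\rho(x)-\rho(x/2))$ is supported in $[1,4]$. The Laplace transforms $H_{i}\widehat{\varphi}_{n}(H_{i}s)$ are entire. In the mollified form of \eqref{double}, move $s_{1}$ to the imaginary axis and $s_{2}$ to the line $-1/H_{i}$. By Lemma 2.2, both the residue at $s_{2}=-s_{1}$ and the remaining integral are $O(H_{i}/H_{n(i)}^{2})$. Therefore
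\begin{equation}\label{tail}
\|T_{i}M_{i}\|_{2}\ll H_{i}(H_{i}/H_{n(i)})^{1/2}\ll\epsilon\ell\,2^{-i}k_{0}(i+1).
\end{equation}

\emph{Changing the mollifier.} Let $\mathscr{G}$ be the set of $\chi$ with $|\mathcal{P}_{m}|\leq k_{m}/10$ for all $m\geq n(0)$. Hoeffding's inequality gives $\E\mathcal{P}_{m}^{k}\leq(Ck)^{k/2}$ for even $k$. So the complement of $\mathscr{G}$ has measure at most
\[
\sum_{m\geq n(0)}\big\langle(10\mathcal{P}_{m}/k_{m})^{k_{m}}\big\rangle\leq\sum_{m\geq0}(C/k_{m})^{k_{m}/2}+o(1)\leq\epsilon^{2}.
\]
On $\mathscr{G}$, \eqref{trunc} gives $E_{k_{m}}(b\mathcal{P}_{m})=e^{b\mathcal{P}_{m}}(1+O(e^{-k_{m}/2}))$ for $|b|\leq1$ and $m\geq n(0)$. Since $E_{k_{m}}$ is positive everywhere,
\[
1_{\mathscr{G}}\,(M_{0}/M_{i})^{6/7}\ll2^{\frac37(n(i)-n(0))}\prod_{n(0)\leq m<n(i)}E_{k_{m}}(-\tfrac67\mathcal{P}_{m}).
\]
We average this using \eqref{expmom}, and treat $M_{0}$ itself in the same way, to get
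\[
\|1_{\mathscr{G}}M_{0}/M_{i}\|_{6/7}\ll2^{\frac{13}{14}(n(i)-n(0))}\ll2^{\frac{13}{14}i}k_{0}^{2}(i+1),\qquad\|1_{\mathscr{G}}M_{0}\|_{6/7}\ll\ell^{13/14}.
\]
Now apply H\"older's inequality, with $\frac53=\frac12+\frac76$. From \eqref{tail} and \eqref{edge} we obtain
\begin{equation}\label{small}
\begin{aligned}
\|1_{\mathscr{G}}T_{i}M_{0}\|_{3/5}&\ll\epsilon\ell\,k_{0}^{3}\,2^{-i/14}(i+1)^{2},\\
\|1_{\mathscr{G}}R_{H_{I}}M_{0}\|_{3/5}&\ll\ell^{\frac{13}{14}+\frac1{25}}(\log\ell)^{C}=o(\ell).
\end{aligned}
\end{equation}

\emph{Conclusion.} Let $\mathscr{Z}$ be the set of $\chi$ with $L'(\frac12,\chi)=0$. On $\mathscr{Z}$ the left side of \eqref{pieces} vanishes. Since $\|\cdot\|_{3/5}^{3/5}$ is subadditive, \eqref{small} gives $\|1_{\mathscr{Z}\cap\mathscr{G}}\Xi\|_{3/5}\ll\epsilon k_{0}^{3}$. By H\"older's inequality and \eqref{head},
\[
\|1_{\mathscr{Z}}\Xi\|_{1}\leq\|1_{\mathscr{Z}\cap\mathscr{G}}\Xi\|_{3/5}^{3/7}\|\Xi\|_{2}^{4/7}+\epsilon\|\Xi\|_{2}\ll\epsilon^{1/7}k_{0}^{2}.
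\]
For small enough $\epsilon$ this is less than $\frac12\langle\Xi\rangle$. By Cauchy-Schwarz, the complement of $\mathscr{Z}$ then has measure at least $\langle\Xi\rangle^{2}/(4\|\Xi\|_{2}^{2})\gg\epsilon/k_{0}^{2}$. Taking $W$ supported in $(0,1)$ proves Theorem 1.3.

\section{Sums of Hecke eigenvalues over quadratic orders}

We now prove Proposition 3.1. Multiply out $S_{1}S_{2}\,\chi(\fl)=\sum_{\fk}\beta(\fk)\chi(\fk)$, and put
\[
U=(X_{1}X_{2}\N\fl)^{1/2},\qquad Z=(Q^{4}/X_{1}X_{2})^{1/6}.
\]
Then $\beta$ is supported on $\frac12U\leq\sqrt{\N\fk}\leq2U$, and $\beta(\fk)\ll\tau_{4}(\fk)(\N\fl/\N\fk)^{1/2}$. We write $\beta(\gamma)$ for $\beta((\gamma))$. For $\chi\in\mathscr{X}$, positive integers $r,m$ and real $t$, we have
\begin{equation}\label{twist}
\sum_{(\fk,m)=1}\beta(r\fk)\chi(\fk)\N\fk^{it}\ll\N\fl\,\frac{\tau(rm)^{C}}{r}(1+|t|)^{C}\mathcal{I}(\chi).
\end{equation}
To see this, apply Mellin inversion to the two weights. The resulting double Dirichlet series is an Euler product, which agrees with $L(s_{1},\chi)L(s_{2},\chi)$ at all $\fp\nmid rm\fl$. At any other $\fp$, put $v=\max(0,v_{\fp}(r)-v_{\fp}(\fl))$. For $\re s_{1},\re s_{2}\geq\frac12$, the ratio of the two Euler factors at $\fp$ is $O((v+1)^{3}\N\fp^{-v/2})$. Moving both variables to the critical line and using Cauchy-Schwarz gives \eqref{twist}.

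Let $\nu$ be the multiplicative function supported on squarefree integers with $\nu(p)=-1$ for $p\mid ND$ and $\nu(p)=-\eta(p)/p$ otherwise. Then $d\sum_{n\mid d}\nu(n)$ equals $g(d)$ if $(d,ND)=1$, and vanishes otherwise. Let $\OO_{d}'$ be the set of nonzero elements of $\OO_{d}$ prime to $d$. We isolate the characters of exact conductor $c=dm$ by M\"obius inversion and apply \eqref{orth}, to get
\[
\sum_{\chi\in\mathscr{F}}W\Big(\frac{c(\chi)}{Q}\Big)S_{1}S_{2}\,\chi(\fl)=\sum_{(m,ND)=1}\sum_{n}\Sigma_{m,n},
\]
where
\[
\Sigma_{m,n}=\frac{h}{w_{K}}\mu(m)\nu(n)\sum_{d\equiv0\,(n)}d\,W\Big(\frac{dm}{Q}\Big)\sum_{\gamma\in\OO_{d}',\;(\gamma,m)=1}\beta(\gamma).
\]
Let $\Sigma_{m,n}^{0}$ be the part of $\Sigma_{m,n}$ with $\gamma\in\mathbf{Z}$.

\medskip
\emph{The main term.} The sum of all the $\Sigma_{m,n}^{0}$ is $\sum_{r\geq1}\beta(r)\mathcal{D}(r)$, where
\begin{equation}\label{diag}
\mathcal{D}(r)=\frac{2h}{w_{K}}\sum_{(c,NDr)=1}(\mu*g)(c)W\Big(\frac{c}{Q}\Big)=\omega\,\varpi(r)Q^{2}+O(\tau(r)^{C}Q^{5/3})
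\end{equation}
and $\omega>0$ is a constant. The second equality follows by Mellin inversion from $\sum(\mu*g)(c)c^{-s}=\zeta(s-1)/\zeta_{K}(s)$. The total weight of the family is $\mathcal{D}(1)+O(Q)$, and $\sum_{r}|\beta(r)|\tau(r)^{C}\ll\N\fl^{1/2}\ell^{C}$. So these terms contribute $\E[S_{1}S_{2}\X(\fl)]+O(\N\fl\,\ell^{C}Q^{-1/3})$ to the average. It remains to show that
\begin{equation}\label{goal}
\sum_{m,n}|\Sigma_{m,n}-\Sigma_{m,n}^{0}|\ll Q^{2}Z^{-\delta}\N\fl^{2}\exp(O(\ell^{\delta})).
\end{equation}

\emph{The terms with $mn>Z$.} For $d\ll Q$ we have
\[
\sum_{n\mid d,\;n>Z/m}|\nu(n)|\ll(m/Z)^{\delta}\prod_{p\mid d}(1+p^{\delta-1})\ll(m/Z)^{\delta}\exp(O(\ell^{\delta})).
\]
In $\Sigma_{m,n}$ we return to characters by \eqref{orth}, write $d=c(\chi)m'$, and apply \eqref{twist} with $r=1$ and modulus $mm'$. The total is
\[
\ll\N\fl\exp(O(\ell^{\delta}))\sum_{m,m'}(m/Z)^{\delta}\tau(mm')^{C}\sum_{q(\chi)\ll Q/mm'}\mathcal{I}(\chi).
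\]
By \eqref{crude} the inner sum is $O((Q/mm')^{2}\ell^{C})$, so this is admissible in \eqref{goal}. The same bound for the $\Sigma_{m,n}^{0}$ follows by taking absolute values.

\medskip
\emph{The terms with $mn\leq Z$.} Put $y(\gamma)=|\gamma-\overline{\gamma}|/\sqrt{D}$, so that $\gamma\in\OO_{d}$ if and only if $d\mid y(\gamma)$. For $\gamma\in\OO_{d}$, the condition $(\gamma,d)=1$ is detected by the sum of $\mu(b)$ over the positive integers $b$ dividing both $d$ and $\gamma$. For $\gamma\notin\mathbf{Z}$, we replace $d$ by the complementary divisor $e=y(\gamma)/d$. With $n_{1}=n/(n,b)$ and $W_{1}(x)=xW(x)$, this gives
\begin{equation}\label{switch}
\Sigma_{m,n}-\Sigma_{m,n}^{0}=\frac{h}{w_{K}}\mu(m)\nu(n)\frac{Q}{m}\sum_{b\leq2U}\mu(b)\sum_{e\geq1}\sum_{\substack{\gamma\in b\OO_{n_{1}e}\\(\gamma,m)=1}}\beta(\gamma)W_{1}\Big(\frac{my(\gamma)}{eQ}\Big).
\end{equation}
The restriction $\gamma\notin\mathbf{Z}$ has been dropped, since $W_{1}$ vanishes near $0$.

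Put $J=mU/(eQ)$. The argument of $W_{1}$ is $2J|\gamma||\sin\arg\gamma|/(U\sqrt{D})$, so only terms with $J\gg1$ occur. By Fourier expansion in $\arg\gamma$ and Mellin inversion in $|\gamma|$, we have on the support of $\beta$
\[
W_{1}\Big(\frac{my(\gamma)}{eQ}\Big)=\frac1J\sum_{k\in\mathbf{Z}}\int_{\mathbf{R}}\omega_{J}(k,t)\Big(\frac{\gamma}{\overline{\gamma}}\Big)^{k}\Big(\frac{|\gamma|}{U}\Big)^{2it}dt,
\]
where $\omega_{J}(k,t)\ll_{A}(1+|k|/J)^{-4}(1+|t|)^{-A}$ for every $A$.

The nonzero elements of $\OO_{n_{1}e}$ form the disjoint union of the sets $r\OO_{e'}'$ over the factorizations $n_{1}e=re'$. We apply \eqref{orth} with modulus $e'$, and then \eqref{twist} with $br$ in place of $r$. The part of the innermost sum in \eqref{switch} belonging to a given $r$ is thus
\[
\ll\N\fl\,\frac{\tau(brm)^{C}}{br\,Jg(e')}\sum_{c(\chi)\mid e'}\tau\Big(\frac{e'}{c(\chi)}\Big)^{C}\Big(1+\frac{|k(\chi)|}{J}\Big)^{-4}\mathcal{I}(\chi).
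\]
Write $e'=c(\chi)m'$. The quantity $Y=Jre'=n_{1}mU/Q$ does not depend on $e$ or $r$. We have $g(e')\gg e'/\ell$, and since $J\gg1$,
\[
1+|k(\chi)|/J\gg1+q(\chi)rm'/Y.
\]
By \eqref{crude}, the sum over $e$ and $r$ is
\[
\ll\N\fl\,\ell^{C}\frac{\tau(bm)^{C}}{bY}\sum_{r,m'}\tau(rm')^{C}\Big(\frac{Y}{rm'}\Big)^{2}\ll\N\fl\,\ell^{C}\frac{\tau(bm)^{C}}{b}\cdot\frac{nmU}{Q}.
\]
Since $n\nu(n)\ll1$, we conclude that $\Sigma_{m,n}-\Sigma_{m,n}^{0}\ll\N\fl\,\ell^{C}\tau(m)^{C}U$. The sum over $mn\leq Z$ is therefore
\[
\ll\N\fl\,\ell^{C}Z^{2}U=\N\fl^{3/2}\ell^{C}Q^{2}Z^{-1}.
\]
This establishes \eqref{goal}, and with it Proposition 3.1.

\section{The large sieve for anticyclotomic characters}

It remains to prove Theorem 1.4. Let $\delta_{0}>0$ be a small absolute constant. After splitting the sum into $O(1)$ parts, we may assume that the $\fa$ lie in one ideal class and that their norms vary by a factor of at most $e^{2\delta_{0}}$. Write $\fa=\alpha\fb^{-1}$ with $\fb$ fixed, choosing one $\alpha$ for each $\fa$, and put $b_{\alpha}=b_{\fa}$. The $\alpha$ are primitive vectors of the lattice $\fb\subset\mathbf{C}$, and no two are proportional. Rescale $\fb$ to have covolume $1$, and write
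\[
\alpha=Re^{u_{\alpha}+i\theta_{\alpha}},\qquad R^{2}\asymp X,\qquad0\leq u_{\alpha}\leq\delta_{0}.
\]
Then $\Delta(\alpha,\beta)=|\alpha\beta\sin(\theta_{\alpha}-\theta_{\beta})|$ is an integer, which vanishes only for $\alpha=\beta$.

\medskip
\emph{Passage to the projective line.} Let $\mathbf{P}_{m}$ be the projective line of $\fb/m\fb$ over $\mathbf{Z}/m$, with its uniform probability measure. It has $\psi(m)$ points. Let $\mathscr{V}_{c}\subset L^{2}(\mathbf{P}_{c})$ be the orthogonal complement of the functions pulled back from the $\mathbf{P}_{c/p}$, $p\mid c$, and let $\mathscr{B}_{c}$ be an orthonormal basis of $\mathscr{V}_{c}$. By the Chinese remainder theorem, $L^{2}(\mathbf{P}_{m})$ is the orthogonal sum of the $\mathscr{V}_{c}$ with $c\mid m$. Two primitive vectors have the same image in $\mathbf{P}_{m}$ if and only if $m\mid\Delta$, so
\begin{equation}\label{proj}
1_{m\mid\Delta(\alpha,\beta)}=\frac{1}{\psi(m)}\sum_{c\mid m}\sum_{\phi\in\mathscr{B}_{c}}\phi(\alpha)\overline{\phi(\beta)}.
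\end{equation}

Let $\chi\in\mathscr{X}$ have conductor $c$ and correspond to $(\xi,k)$. Identify the $\OO$-module $\fb/c\fb$ with $\OO/c$, and extend $\xi$ by zero to a function on $\mathbf{P}_{c}$. Then $\chi(\fa)$ equals $\xi(\alpha)e^{2ik\theta_{\alpha}}$ times a constant of modulus one. For $p\mid c$, the units of $\OO/c$ which are rational modulo $c/p$ preserve the fibers of $\mathbf{P}_{c}\to\mathbf{P}_{c/p}$, and $\xi$ is nontrivial on them. Hence $\xi\in\mathscr{V}_{c}$. Distinct $\xi$ are orthogonal and have norm at most $1$. By Bessel's inequality, it suffices to prove
\begin{equation}\label{sieve}
\sum_{Y\leq c(1+|k|)<2Y}\frac{c}{\psi(c)}\mathcal{E}_{c,k}(b)\ll(R^{2}+Y^{2})\|b\|^{2},
\end{equation}
where $\|b\|^{2}=\sum|b_{\alpha}|^{2}$ and $\mathcal{E}_{c,k}(b)=\sum_{\phi\in\mathscr{B}_{c}}|\sum_{\alpha}b_{\alpha}\phi(\alpha)e^{2ik\theta_{\alpha}}|^{2}$.

\medskip
\emph{The kernel.} Let $w$ be the function on $(0,\infty)$ with Mellin transform
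\[
\widetilde{w}(s)=s(1-s^{2})\zeta(2+s)\zeta(2-s)\Gamma(2+s)\Gamma(2-s).
\]
This transform is odd, holomorphic in $|\re s|<2$, and of exponential decay. So $w(1/x)=-w(x)$ and $w(x)\ll\min(x,1/x)^{3/2}$. For $Y>0$ define
\[
\mathscr{K}_{Y}(\alpha,\beta)=\sum_{m\mid\Delta(\alpha,\beta)}\int_{0}^{\infty}\frac{w(mJ/Y)}{(1+J^{-2})(1+J^{2}\sin^{2}(\theta_{\alpha}-\theta_{\beta}))}\frac{dJ}{J}.
\]
For $\alpha\neq\beta$, substitute $m\mapsto\Delta/m$ and $J\mapsto1/(J|\sin(\theta_{\alpha}-\theta_{\beta})|)$. This exchanges the two factors in the denominator and sends $mJ$ to $|\alpha\beta|/(mJ)$. For $\alpha=\beta$, use $\sum_{m}|w(mx)|\ll1/x$. We obtain
\begin{equation}\label{anti}
\mathscr{K}_{Y}(\alpha,\beta)+\mathscr{K}_{|\alpha\beta|/Y}(\alpha,\beta)=0\quad(\alpha\neq\beta),\qquad\mathscr{K}_{Y}(\alpha,\alpha)\ll Y.
\end{equation}

\emph{Positivity.} The Fourier expansion of the Poisson kernel gives
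\[
\frac{J}{(1+J^{-2})(1+J^{2}\sin^{2}\theta)}=\sum_{k\in\mathbf{Z}}\mathcal{G}_{k}(J)e^{2ik\theta},\qquad\mathcal{G}_{k}(J)=(1+J^{-2})^{-3/2}\Big(\frac{\sqrt{1+J^{2}}-1}{\sqrt{1+J^{2}}+1}\Big)^{|k|}.
\]
Each $\mathcal{G}_{k}$ increases from $0$ to $1$, and the probability measure $d\mathcal{G}_{k}$ gives mass $\gg1$ to a range $J\asymp1+|k|$, uniformly in $k$. Together with \eqref{proj}, this yields the absolutely convergent expansion
\begin{equation}\label{spec}
\mathscr{K}_{Y}(\alpha,\beta)=\frac1Y\sum_{c,k}\Omega_{c,k}(Y)\sum_{\phi\in\mathscr{B}_{c}}\phi(\alpha)\overline{\phi(\beta)}e^{2ik(\theta_{\alpha}-\theta_{\beta})},
\end{equation}
where
\[
\Omega_{c,k}(Y)=Y\int_{0}^{\infty}\sum_{r\geq1}\frac{w(crJ/Y)}{\psi(cr)}\mathcal{G}_{k}(J)\frac{dJ}{J^{2}}.
\]
We insert the Mellin integral for $w$, with $s=z-1$ and $\re z=\frac32$, and use
\[
\sum_{r\geq1}\frac{r^{1-z}}{\psi(cr)}=\frac{\zeta(z)}{\psi(c)}\prod_{p\nmid c}\Big(1-\frac{p^{-z}}{p+1}\Big),\qquad\int_{0}^{\infty}J^{-z-1}\mathcal{G}_{k}(J)\,dJ=\frac1z\int_{0}^{\infty}J^{-z}d\mathcal{G}_{k}(J).
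\]
The result is
\begin{equation}\label{Omega}
\Omega_{c,k}(Y)=\frac{c}{\psi(c)}\sum_{n\geq1}t_{c}(n)\int_{0}^{\infty}v\Big(\frac{cnJ}{Y}\Big)d\mathcal{G}_{k}(J),
\end{equation}
where $t_{c}$ and $v$ are defined by
\begin{align*}
\sum_{n\geq1}t_{c}(n)n^{-z}&=\zeta(1+z)\prod_{p\nmid c}\Big(1-\frac{p^{-z}}{p+1}\Big),\\
\widetilde{v}(z)&=(z-1)\zeta(z)\Gamma(z+1)\cdot(2-z)\zeta(3-z)\Gamma(3-z).
\end{align*}
Since $\frac1{p+1}<\frac1p$, we have $t_{c}(n)\geq0$, and $t_{c}(1)=1$.

To see that $v$ is positive, consider $\varphi(x)=x/(e^{x}-1)$, which satisfies $\varphi'<0$ and $\varphi''>0$ on $[0,\infty)$. Integrating by parts in Riemann's integral for $\Gamma(z)\zeta(z)$ shows that $-\varphi'(x)$ has Mellin transform $(z-1)\zeta(z)\Gamma(z)$, and that $x\varphi''(x)$ has Mellin transform $(z-1)\zeta(z)\Gamma(z+1)$. Therefore
\[
v(x)=-x\int_{0}^{\infty}\varphi''(xy)\varphi'(y)y^{3}dy\asymp\min(x,x^{-3}).
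\]
Thus $\Omega_{c,k}(Y)>0$ always, and $\Omega_{c,k}(Y)\gg c/\psi(c)$ when $c(1+|k|)\asymp Y$.

The function $\widetilde{v}(z)$ decays like $e^{-\pi|\operatorname{Im}z|}$ up to a polynomial, and its poles nearest to $\re z=\frac32$ are the simple poles at $-1$ and $3$. Shifting contours shows that $v$ extends holomorphically to $|\arg x|\leq1$, with $v(x)\ll\min(|x|,|x|^{-3})\ll v(|x|)$ there. By \eqref{Omega} and Cauchy's estimates, for $|u|<1$ we have
\begin{equation}\label{taylor}
e^{-u}\Omega_{c,k}(Ye^{u})=\Omega_{c,k}(Y)\Big(1+\sum_{n\geq1}\omega_{n}(c,k,Y)u^{n}\Big),\qquad|\omega_{n}(c,k,Y)|\leq C_{0},
\end{equation}
where $C_{0}$ is an absolute constant.

\medskip
\emph{End of the proof.} By \eqref{spec}, the Hermitian form
\[
\mathcal{H}_{Y}(b)=\sum_{\alpha,\beta}b_{\alpha}\overline{b_{\beta}}\mathscr{K}_{Y}(\alpha,\beta)=\frac1Y\sum_{c,k}\Omega_{c,k}(Y)\mathcal{E}_{c,k}(b)
\]
is positive semidefinite. Put $Y'=R^{2}/Y$, and let $B$ be the largest eigenvalue of $\mathcal{H}_{Y}+\mathcal{H}_{Y'}$. It is finite, since there are finitely many $\alpha$. We have $|\alpha\beta|/Y=Y'e^{u_{\alpha}+u_{\beta}}$, so \eqref{anti} gives
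\[
\mathcal{H}_{Y}(b)+\sum_{\alpha,\beta}b_{\alpha}\overline{b_{\beta}}\mathscr{K}_{Y'e^{u_{\alpha}+u_{\beta}}}(\alpha,\beta)=O\big((Y+Y')\|b\|^{2}\big).
\]
Expand the second term by \eqref{spec}, \eqref{taylor} and the binomial theorem. By Cauchy-Schwarz, it differs from $\mathcal{H}_{Y'}(b)$ by at most
\[
C_{0}\sum_{n\geq1}\sum_{i=0}^{n}\binom{n}{i}\mathcal{H}_{Y'}(bu^{i})^{1/2}\mathcal{H}_{Y'}(bu^{n-i})^{1/2}\leq C_{0}B\|b\|^{2}\sum_{n\geq1}(2\delta_{0})^{n},
\]
where $bu^{i}$ is the sequence $b_{\alpha}u_{\alpha}^{i}$. Choose $\delta_{0}$ so that the right side is at most $\frac12B\|b\|^{2}$. Then $B\leq O(Y+Y')+\frac12B$, and so $B\ll Y+Y'$. The left side of \eqref{sieve} is therefore
\[
\ll Y\mathcal{H}_{Y}(b)\leq YB\|b\|^{2}\ll(Y^{2}+R^{2})\|b\|^{2},
\]
which proves Theorem 1.4.

\section*{References}
\begingroup\setlength{\parindent}{0pt}\setlength{\parskip}{5pt}

[BT] A. Burungale and Y. Tian, \emph{Horizontal non-vanishing of Heegner points and toric periods}, Adv. Math. 362

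[CaH] F. Castella and M.-L. Hsieh, \emph{Heegner cycles and $p$-adic L-functions}, Math. Ann. 370

[CLMR] V. Chandee, X. Li, K. Matom\"aki and M. Radziwi\l\l, \emph{The eighth moment of Dirichlet L-functions II}, Duke Math. J. 173

[ChH] M. Chida and M.-L. Hsieh, \emph{Special values of anticyclotomic L-functions for modular forms}, J. Reine Angew. Math. 741

[CFKRS] J. B. Conrey, D. Farmer, J. Keating, M. Rubinstein and N. Snaith, \emph{Integral moments of L-functions}, Proc. London Math. Soc. 91

[CIS] J. B. Conrey, H. Iwaniec and K. Soundararajan, \emph{Asymptotic large sieve}, arXiv:1105.1176

[CV] C. Cornut and V. Vatsal, \emph{Nontriviality of Rankin-Selberg L-functions and CM points}, London Math. Soc. Lecture Note Ser. 320

[DFI] W. Duke, J. Friedlander and H. Iwaniec, \emph{Bounds for automorphic L-functions}, Invent. Math. 112

[GJ] S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\mathrm{GL}(2)$ and $\mathrm{GL}(3)$}, Ann. Sci. \'Ecole Norm. Sup. 11

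[HT] R. R. Hall and G. Tenenbaum, \emph{Divisors}, Cambridge Tracts in Math. 90

[IK] H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, AMS Colloquium Publications 53

[LR] S. Lester and M. Radziwi\l\l, \emph{Signs of Fourier coefficients of half-integral weight modular forms}, Math. Ann. 379

[Li] X. Li, \emph{Moments of quadratic twists of modular L-functions}, Invent. Math. 237

[MV] P. Michel and A. Venkatesh, \emph{Heegner points and non-vanishing of Rankin/Selberg L-functions}, Clay Math. Proc. 7

[RS] M. Radziwi\l\l{} and K. Soundararajan, \emph{Moments and distribution of central L-values of quadratic twists of elliptic curves}, Invent. Math. 202

[SY] K. Soundararajan and M. Young, \emph{The second moment of quadratic twists of modular L-functions}, J. Eur. Math. Soc. 12

[Te] N. Templier, \emph{A nonsplit sum of coefficients of modular forms}, Duke Math. J. 157

[Y] M. Young, \emph{The large sieve for self-dual Eisenstein series of varying levels}, arXiv:2208.03358

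\endgroup
\end{document}
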